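\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\title{K-stability and ampleness of the CM line bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The CM line bundle is ample on the Hilbert scheme of polarised varieties with rational singularities, once the level of the embedding is large. For Fano varieties, geometric invariant theory for this linearisation recovers K-stability exactly.
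\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove that K-stability of Fano varieties is stability in the sense of Mumford, for an ample linearisation:

\begin{theorem}\label{t_fano}
Fix a positive integer $n$ and numbers $v>0$ and $0<\epsilon\leq 1$. Let $\mathfrak F$ be the set of $\Q$-Fano varieties $X$ of dimension $n$ with $(-K_X)^n=v$ and $\delta(X)\geq\epsilon$. Pick $I$ so that $L=-IK_X$ is very ample for every $X\in\mathfrak F$, and fix the Hilbert polynomial of $L$. Let $H_m$ be the scheme of these varieties, embedded in $\PP^N$ by $|mL|$, with its action of $G=\SL_{N+1}$.

If $m$ is sufficiently large then
\begin{enumerate}
\item the CM line bundle $\lambda$ is ample on $H_m$,
\item a point of $H_m$ is semistable, polystable or stable for $\lambda$ if and only if the variety is respectively K-semistable, K-polystable or K-stable, and
\item $\lambda$ extends to an ample linearisation on a projective $G$-equivariant compactification $\bar H_m$ of $H_m$, no point of $\bar H_m\setminus H_m$ is semistable, and $\bar H_m\git G$ is the K-moduli space.
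\end{enumerate}
\end{theorem}

Every $\Q$-Fano variety, stable or not, belongs to $\mathfrak F$ for suitable $n$, $v$ and $\epsilon$. Part (1) is a case of a result about arbitrary polarisations, in which there is no stability hypothesis:

\begin{theorem}\label{t_ample}
Fix a polynomial $h$. There is an integer $m_0$ with the following property.

Let $f\colon (X,L)\to S$ be a family of polarised varieties with rational singularities and Hilbert polynomial $h$. Suppose that the family has a frame of level $m\geq m_0$ and that the resulting morphism from $S$ to the Hilbert scheme is quasi-finite. Then the CM line bundle is ample on $S$.
\end{theorem}

The base need not be proper, normal or reduced. Frames are defined in \S2.1, as is the scheme $H_m$ of framed polarised manifolds which appears in our last result.

\begin{theorem}\label{t_csck}
Let $(X,L)$ be a polarised manifold with a K\"ahler metric of constant scalar curvature in $c_1(L)$. Suppose that the reduced base of the versal deformation of $(X,L)$ is smooth.

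If $m$ is sufficiently large and divisible then $(X,L)$ is a polystable point of $H_m$ for the ample linearisation $\lambda$.
\end{theorem}

Mumford and Gieseker built the moduli space of stable curves as a quotient of a Hilbert scheme. In higher dimensions the classical linearisations give the wrong answer. A stable variety of general type can be asymptotically Chow unstable \cite{WX}, and so the construction of its moduli space relies instead on the minimal model program and on the boundedness theorem of Hacon, M\textsuperscript{c}Kernan and Xu \cite{HMX}. For other polarisations even manifolds cause trouble. Donaldson \cite{Donaldson01} proved that constant scalar curvature implies asymptotic Chow stability when the automorphism group is discrete, but there is a K\"ahler--Einstein Fano manifold which is asymptotically Chow unstable \cite{OSY}. There is no condition on automorphisms in \eqref{t_fano} or \eqref{t_csck}.

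The line bundle whose weights detect K-stability is the CM line bundle \cite{FS,Tian97,PT}. Fine and Ross \cite{FR} showed that it can have negative degree on a curve of unstable varieties, and its lack of ampleness is the usual reason for treating K-stability as an analogue of geometric invariant theory rather than an instance of it. Positivity is known when the varieties are stable: $\lambda$ is ample on the moduli space of stable varieties \cite{PX} and on the K-moduli space \cite{CP,XZ,LXZ}. By \eqref{t_ample}, it is enough to raise the level of the embedding to make $\lambda$ ample on the unstable locus as well.

Here is the idea behind \eqref{t_ample}, when $S$ is a complete curve and $f$ is smooth. Normalise $L$ so that $f_*L^m$ is trivial. Then $L$ is nef, and so the bundles $E_k=f_*(\omega_{X/S}\otimes L^k)$ are nef for $k\geq 1$. On the other hand, a line subbundle of $E_k$ defines an effective divisor on $X$, and intersecting with $L^n$ bounds its degree. Hence
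\[
0\leq \deg E_k\leq C_k\,(K_{X/S}+kL)\cdot L^n.
\]
The degree of $E_k$ is a polynomial in $k$, so that $n+2$ of these inequalities bound all of its coefficients in terms of the first two. These bounds do not involve $m$. By Serre duality the same polynomial computes $\deg f_*L^m$, which is zero. If $m$ is large then the first two terms must nearly cancel, and this says that the CM degree is roughly a positive constant times $mL^{n+1}$. For a general base we use Viehweg's weak positivity \cite{Viehweg} for the first inequality, and Chow forms and resultants for the second.

For \eqref{t_csck} we write $\lambda$ as one main term plus small corrections, each with a semipositive metric. The corrections cancel the higher Futaki characters which obstruct Chow stability. Along the orbit of $X$ the main term is controlled by the K-energy, and the Ohsawa--Takegoshi theorem converts the metric into sections. For (2) of \eqref{t_fano} we extend sections by zero from the K-moduli space.

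We should say what is not proved. Parts (2) and (3) of \eqref{t_fano} use the K-moduli theorem \eqref{t_kmoduli}, so they identify that space as a quotient but do not construct it independently. We do not know whether the hypothesis on deformations can be dropped from \eqref{t_csck}, and we prove no converse to \eqref{t_csck} beyond the Fano case.

\section{Preliminaries}

\subsection{Notation and conventions}

Schemes are separated and of finite type over $\mathbb C$. We write $\Q$-line bundles additively, and $\PP(\mathcal V)$ parametrises quotients of rank one. A \emph{polarised variety} $(X,L)$ is a normal projective variety of dimension $n\geq1$, with rational singularities, together with an ample line bundle. A \emph{family} is a flat projective morphism $f\colon X\to S$ and a line bundle $L$ on $X$, whose fibres are polarised varieties. If $L^m$ is very ample and has no higher cohomology on every fibre, then a \emph{frame of level $m$} is an isomorphism $\PP(f_*L^m)\simeq\PP^N\times S$. It embeds $X$ in $\PP^N\times S$.

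In \eqref{t_csck}, $H_m$ is the scheme of framed polarised manifolds of level $m$ with the same Hilbert polynomial $h$ as $(X,L)$. It is the scheme of $m$th roots of $\OO(1)$ in the relative Picard scheme over an open subset of the Hilbert scheme, and it is finite over this open subset. A universal $L$ exists \'etale locally. If $k$ and $h(k)$ are positive then $L^{kh(k)}\otimes f^*(\det Rf_*L^k)^{-1}$ does not depend on the local choices. So if $m$ is sufficiently divisible then $H_m$ carries a framed family, polarised by a power of $L$ which depends only on $h$, and \eqref{t_ample} applies.

Following \cite{GIT}, a point $x$ of a $G$-scheme $H$ is \emph{semistable} for a linearised $\Q$-line bundle $\lambda$ if there is an invariant section $s$ of a positive multiple of $\lambda$ such that $H_s=\{s\neq0\}$ is affine and contains $x$. It is \emph{polystable} if its orbit is also closed in $H_s$, and \emph{stable} if moreover its stabiliser is finite.

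Ampleness may be checked on the reduction, or after a finite flat surjective base change. It is preserved by quasi-finite pullback. See \cite[4.5.14, 5.1.12, 6.6.3]{EGA}. We call a $\Q$-line bundle $\theta$ on a quasi-projective scheme \emph{weakly positive} if $\theta+B$ is ample for every ample $\Q$-line bundle $B$. These classes form a convex cone which contains the semi-ample classes.

\subsection{The CM line bundle}

For any family, $p(k)=\det Rf_*L^k$ is a polynomial in $k\in\mathbb Z$, with coefficients in $\Pic(S)_\Q$, compatibly with base change; see \cite{KM} and \cite[Appendix A]{BE}. Write
\[
p(k)=a_{n+1}k^{n+1}+\dots+a_0\qquad\text{and}\qquad h(k)=b_nk^n+\dots+b_0.
\]
We put
\[
e=\frac{a_{n+1}}{b_n},\qquad \kappa=-\frac{2a_n}{b_n},\qquad \mu=-\frac{2b_{n-1}}{b_n}\qquad\text{and}\qquad \lambda=\kappa-\mu e.
\]
Up to a positive factor $\lambda$ is the CM line bundle of \cite{PT}. It does not change if $L$ is twisted by a line bundle from $S$ or replaced by a power. If $S$ is normal, $K_{X/S}$ is $\Q$-Cartier and $d=n!\,b_n$, then Riemann--Roch expresses these classes as Deligne pairings:
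\[
e=\frac{\langle L^{n+1}\rangle}{(n+1)d}\qquad\text{and}\qquad\kappa=\frac{\langle K_{X/S},L^n\rangle}{d}.
\]
In particular, if $L=-IK_{X/S}$ then $\lambda=-e/I$.

\subsection{Chow forms}

The following is Theorem 4 of \cite{KM} and the construction of the Chow divisor which accompanies it.

\begin{theorem}\label{t_chow}
Let $\mathcal V$ be a vector bundle on $S$. Let $\mathcal F$ be a coherent sheaf on $\PP(\mathcal V)$, flat over $S$, whose fibres have Hilbert polynomial $Dj^r/r!+O(j^{r-1})$.

Then the determinant of cohomology of $\mathcal F(j)$ is a polynomial of degree at most $r+1$ in $j$. If the line bundle $M$ is its $(r+1)$st difference, then the Chow form is a surjection $\mathcal V^{\otimes D(r+1)}\to M$ which commutes with base change.
\end{theorem}

\subsection{Direct images}

Given a family and $k\geq1$, let $E_k=f_*(\omega_{X/S}\otimes L^k)$. By Kodaira vanishing this is a vector bundle which commutes with base change. By duality its rank and determinant are
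\[
r_k=(-1)^nh(-k)\qquad\text{and}\qquad \det E_k=(-1)^{n+1}p(-k).
\]

\begin{theorem}\label{t_viehweg}
Let $f\colon(X,L)\to S$ be a family over a reduced quasi-projective scheme. If $L$ is semi-ample on $X$ then $\det E_k$ is weakly positive for every $k\geq1$.
\end{theorem}
\begin{proof}
$E_k$ is weakly positive over all of $S$ in the sense of Viehweg, by \cite[6.16]{Viehweg} and its extension to fibres with rational singularities in \cite[\S8.4]{Viehweg}. This property passes to the determinant \cite[2.20]{Viehweg}.
\end{proof}

\subsection{Extension by zero}

\begin{lemma}\label{l_zero}
Let $H$ be a $G$-scheme, let $U$ be an invariant open subscheme and let $s$ be an invariant section over $U$ of a linearised line bundle on $H$. Suppose that the pullback of $s$ extends to a section on the normalisation $H^\nu$ which vanishes at every point over $H\setminus U$.

Then a power of $s$ extends to an invariant section on $H$ which vanishes at every point of $H\setminus U$.
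\end{lemma}
\begin{proof}
Let $\mathfrak a$ be the ideal of the reduced complement of $U$. Work on an affine open subset $\operatorname{Spec}R$ on which the line bundle is trivial, and let $\bar R$ be the image of $R$ in the ring of functions on $U\cap\operatorname{Spec}R$.

A power of $s$ belongs to $\mathfrak aR^\nu$. So on the reduction of $U$, the section $s$ satisfies a monic equation whose other coefficients lie in $\mathfrak a$. A power of this equation holds on $U$. Thus $B=\bar R[s]$ is finite over $\bar R$ and $s^a\in\mathfrak aB$ for some $a$. As $B/\bar R$ is supported outside $U$, we have $\mathfrak a^cB\subset\bar R$ for some $c$. Therefore $s^{a(j+c)}\in\mathfrak a^j\bar R$.

If $j$ is large then $\mathfrak a^j\to\mathfrak a^j\bar R$ is injective, by Artin--Rees. So $s^{a(j+c)}$ has a unique lift to $\mathfrak a^j$. By uniqueness the lifts glue to an invariant section.
\end{proof}

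\subsection{Fano varieties}

A \emph{$\Q$-Fano variety} is a projective variety with klt singularities and ample anticanonical divisor. Families are required to satisfy Koll\'ar's base change condition. If $s_1,\dots,s_l$ is a basis of $H^0(X,-kK_X)$ then $\frac1{kl}\sum\operatorname{div}s_i$ is a \emph{basis type divisor}. Let $\delta_k$ be the infimum of the log canonical thresholds of these divisors. Then $\delta_k$ converges to $\delta(X)$, and $X$ is K-semistable if and only if $\delta(X)\geq1$ \cite{FO,BJ}.

\begin{theorem}\label{t_kmoduli}
The set $\mathfrak F$ of \eqref{t_fano} is bounded. Its members with the given Hilbert polynomial form the stack $[H_m/\PGL_{N+1}]$, where $H_m$ is a scheme which maps injectively to the Hilbert scheme. Further,
\begin{enumerate}
\item The K-semistable locus $U\subset H_m$ is open and it has a projective good quotient $U\to M$. The closed orbits are those of the K-polystable varieties. Such a variety is K-stable exactly when its automorphism group is finite.
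\item The class $-e$, formed with $L=-IK_{X/U}$, descends to an ample $\Q$-line bundle on $M$.
\item After a finite base change, a K-semistable family over a punctured curve can be completed with a K-semistable fibre.
\item If $\delta(X)<1$ then $X$ has a special test configuration with negative Futaki invariant whose central fibre $X_0$ satisfies $\delta(X_0)=\delta(X)$.
\end{enumerate}
\end{theorem}
\begin{proof}
This collects the main results of \cite{Jiang,BLX,BX,ABHLX,BHLX,CP,XZ,BLZ,LXZ}. See \cite{Xu} for a unified account.
\end{proof}

\subsection{Energy functionals}

We write metrics on line bundles as weights $\phi$, so that the squared norm is $|\cdot|^2e^{-\phi}$ and the curvature is $dd^c\phi$. Let $(X,L)$ be a polarised manifold. Fix a metric $\phi_0$ on $L$ such that $\omega=dd^c\phi_0$ is K\"ahler. For a K\"ahler potential $u$ let $\omega_u=\omega+dd^cu$ and $\MA(u)=\omega_u^n/d$. Put
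\[
\EE(u)=\int_0^1\!\!\int_Xu\MA(tu)\,dt,\qquad
J(u,w)=\EE(w)-\EE(u)+\int_X(u-w)\MA(w),
\]
and $J(u)=J(u,0)$. Then $J(u,w)\geq0$ depends only on the two K\"ahler forms, and $J(u)=\sup u-\EE(u)+O(1)$. Up to a factor which depends only on $n$, the function $J(\cdot,\cdot)$ is symmetric and satisfies the triangle inequality \cite[1.8]{BBEGZ}. For a closed $(1,1)$-form $\chi$ let
\[
\mathcal J_\chi(u)=\frac nd\int_0^1\!\!\int_Xu\,\chi\wedge\omega_{tu}^{n-1}\,dt-\frac nd\,\EE(u)\int_X\chi\wedge\omega^{n-1}.
\]
Then $\mathcal J_\omega(u)=\EE(u)-\int u\MA(u)$, and the K-energy is
\[
\mathcal M(u)=\int_X\log\frac{\omega_u^n}{\omega^n}\,\MA(u)+\mathcal J_{-\Ric\omega}(u).
\]
Let $A\subset\Aut(X)$ be the identity component of the group which preserves $L$. Let $J_A(u)$ be the infimum of $J$ over the forms $a^*\omega_u$, for $a\in A$.

\begin{theorem}\label{t_analytic}
\leavevmode
\begin{enumerate}
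\item For each $k$ there is a constant $C$ such that if $\sup u=0$ then
\[
\log\int_Xe^{-ku}\omega^n\leq C(1+J(u)).
\]
\item If $c_1(L)$ contains a metric of constant scalar curvature then there are constants $\alpha_0>0$ and $C$ such that $\mathcal M\geq\alpha_0J_A-C$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) is \cite[1.1]{BB}. (2) is \cite[1.5]{BDL}, where the infimum is over $\Aut^0(X)$. As $\Aut^0(X)/A$ is compact, the quasi-triangle inequality shows that the two versions are equivalent.
\end{proof}

\section{Ampleness}

\begin{lemma}\label{l_resultant}
Let $f\colon X\to S$ be a flat family of subvarieties of $\PP(\mathcal V)$, of dimension $n$ and degree $D$, where $S$ is connected. Let $\mathcal N$ be a coherent sheaf on $X$, flat over $S$, whose restriction to every fibre is torsion free of rank one and has no higher cohomology. Suppose that $E=f_*\mathcal N$ has rank $r>0$.

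Then there is a class $\nu(\mathcal N)\in\Pic(S)_\Q$ such that
\[
\det Rf_*\mathcal N(j)-\det Rf_*\OO(j)=\frac{Dj^n}{n!}\,\nu(\mathcal N)+O(j^{n-1}),
\]
and $D^r(r\nu(\mathcal N)-\det E)$ is a quotient of a tensor power of $\mathcal V$. The power depends only on the Hilbert polynomials and the quotient map commutes with base change.
\end{lemma}
\begin{proof}
Let $\pi\colon P\to S$ be the bundle of lines in $E$. On $X\times_SP$ there is a tautological map $\OO_P(-1)\to\mathcal N$. It is injective on every fibre over $P$. So its cokernel $\mathcal F$ is flat over $P$, with fibres supported in dimension at most $n-1$. The determinant of cohomology of $\mathcal F(j)$ is
\[
\pi^*\bigl(\det Rf_*\mathcal N(j)-\det Rf_*\OO(j)\bigr)+\chi(\OO(j))\,\OO_P(1).
\]
By \eqref{t_chow} this has degree at most $n$ in $j$, which gives the first statement. Its $n$th difference is $\OO_P(D)\otimes\pi^*B$, where $B$ is a line bundle of class $D\nu(\mathcal N)$.

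By \eqref{t_chow} again there is a tensor power $T$ of $\mathcal V$ and a map
\[
T\longrightarrow \Sym^D(E^\vee)\otimes B
\]
whose image has no base points on any fibre of $\pi$. The resultant of $r$ forms of degree $D$ in $r$ variables has degree $D^{r-1}$ in each form, and it transforms by the $D^r$th power of the determinant. Polarising it gives a map
\[
T^{\otimes rD^{r-1}}\longrightarrow B^{\otimes rD^{r-1}}\otimes(\det E)^{-D^r}.
\]
This is surjective, since $r$ general members of a base point free linear system on $\PP^{r-1}$ have no common zero.
\end{proof}

\begin{proof}[Proof of \eqref{t_ample}]
We first choose $m_0$. Let $\Lambda$ be the rational vector space with basis the symbols $a_0,\dots,a_{n+1}$. The formulae of \S2.2 define elements $p(k)$, $e$, $\kappa$ and $\lambda$ of $\Lambda$. Pick a set $\Sigma$ of $n+2$ positive integers $k$ such that $r_k>0$. For $k\in\Sigma$ let
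\[
\theta_k=(-1)^{n+1}p(-k)\qquad\text{and}\qquad\theta'_k=r_k\bigl(\kappa+(n+1)ke\bigr)-\theta_k.
\]
Let $\mathcal C$ be the cone spanned by all of these. By Vandermonde the $\theta_k$ form a basis of $\Lambda$, and so the sum of all the $\theta_k$ and $\theta'_k$ is an interior point of $\mathcal C$. This sum is a positive multiple of $\lambda+ce$, for some $c\in\Q$. Now
\[
z_m=\frac{p(m)}{mh(m)}
\]
converges to $e$ in $\Lambda$. Hence there is an $m_0$, which depends only on $h$, such that
\[
\lambda-e+(c+1)z_m\in\mathcal C\qquad\text{for all}\qquad m\geq m_0.
\]

Suppose that we are given a family as in the statement. Note that $S$ is quasi-projective, as it is quasi-finite over the Hilbert scheme. The frame gives $L^m\simeq\OO(1)\otimes f^*B$ for a line bundle $B$ on $S$. Write $B$ as a difference of two very ample line bundles and pull back by the $m$th power maps of the two projective spaces. This gives a finite flat cover of $S$ on which $B$ has an $m$th root. Passing to this cover, reducing and twisting $L$, we may assume that $S$ is reduced and $L^m=\OO(1)$.

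We now map $\Lambda$ to $\Pic(S)_\Q$. As $f_*L^m$ is trivial, $z_m$ maps to zero. Apply \eqref{t_chow} to $\OO_X$, with $\mathcal V$ trivial. We see that a positive multiple of $e$ is generated by the coefficients of the Chow form. A subvariety is determined by its Chow form, so the corresponding morphism is quasi-finite and $e$ is ample.

As $L$ is semi-ample, $\theta_k=\det E_k$ is weakly positive by \eqref{t_viehweg}. Finally let $\mathcal N=\omega_{X/S}\otimes L^k$. This is flat over $S$ as the fibres are Cohen--Macaulay. We have
\[
\det E_{k+j}-p(j)=\bigl((n+1)ka_{n+1}-2a_n\bigr)j^n+O(j^{n-1}),
\]
so that $\nu(\mathcal N)=\kappa+(n+1)ke$. Thus $\theta'_k$ is semi-ample by \eqref{l_resultant}.

It follows that $\lambda-e$ is weakly positive, and so $\lambda$ is ample.
\end{proof}

\section{Constant scalar curvature}

Fix $(X,L)$ as in \eqref{t_csck}. Replacing $L$ by the power from \S2.1, we may assume that $H_m$ carries a framed family. In this section we only consider smooth families whose fibres have the same polynomial $\chi(qK+kL)$ as $(X,L)$. These fibres form a bounded family, by Matsusaka's theorem.

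The determinant $p(q,k)=\det Rf_*(qK+kL)$ is a polynomial of degree at most $n+1$, where $K$ is the relative canonical divisor \cite[Appendix A]{BE}. We now let $\Lambda$ be the vector space with a basis of symbols for its coefficients. The coefficients of top degree are positive multiples of the Deligne pairings of $K$ and $L$. So $\Lambda$ contains $e$, $\kappa$ and $\lambda$, as expressed by pairings in \S2.2, and also
\[
z_m=\frac{p(0,m)}{mh(m)}\qquad\text{and}\qquad
e_\beta=\frac{\langle(K+\beta L)^{n+1}\rangle}{(n+1)(K_X+\beta L)^n},
\]
for integers $\beta\geq n+2$. Expanding, we get
\[
z_m=e+O(1/m)\qquad\text{and}\qquad e_\beta=\beta e+\lambda+O(1/\beta).
\]

\begin{lemma}\label{l_cone}
There are $\theta_1,\dots,\theta_l\in\Lambda$ and $c\in\Q$ such that
\begin{enumerate}
\item $\lambda+ce$ is an interior point of the cone spanned by the $\theta_i$, and
\item in every family a positive multiple of $\theta_i$ is a quotient of a tensor product of bundles $E_k$. The multiple and the factors do not depend on the family, and the quotient map commutes with base change.
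\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal N=qK+kL$, where $1\leq q\leq n+2$ and $k$ runs over $n+2$ fixed large integers. The classes $p(q,k)$ span $\Lambda$. By boundedness we may assume that $\mathcal N$ has no higher cohomology on the fibres, and that $f_*\mathcal N$ is a non-zero quotient, by multiplication, of a tensor product of $q$ bundles $E_{k'}$. So $p(q,k)$ satisfies (2).

If $b$ is large then $K+bL$ embeds every family in $\PP(E_b)$. By \eqref{l_resultant} the class
\[
p_b(q,k)=\chi(\mathcal N)\,\frac{\langle\mathcal N,(K+bL)^n\rangle}{(K_X+bL)^n}-p(q,k)
\]
also satisfies (2). As $b$ tends to infinity it converges to
\[
\chi(\mathcal N)\bigl(q\kappa+(n+1)ke\bigr)-p(q,k).
\]
The sum of these limits and of the classes $p(q,k)$ is a positive multiple of $\lambda+ce$, for some $c$, and it is an interior point of the cone which they span. It remains an interior point after a small perturbation of the generators. So we may take the classes $p(q,k)$ and $p_b(q,k)$, for one large $b$.
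\end{proof}

Consider a framed family over a smooth quasi-projective variety $S$. Normalise $L$ to be the $\Q$-line bundle $\OO(1)/m$, with its Fubini--Study metric $\phi$. Locally on $S$ it is a line bundle, and the metrics which follow do not depend on the local choices.

Each $E_k$ has the $L^2$ metric $\int|\sigma|^2e^{-k\phi}$, and we give $\theta_i$ the quotient metric. By the theorem of Aubin and Yau, on each fibre there is a unique positive metric $\psi_\beta$ on $K+\beta L$ such that
\[
\frac{(dd^c\psi_\beta)^n}{(K_X+\beta L)^n}=e^{\psi_\beta-\beta\phi}.
\]
We give $e_\beta$ the Deligne metric of $\psi_\beta$.

Call a metric \emph{moderate} if its weight is at most the weight of a continuous semi-algebraic metric. By the \L ojasiewicz inequality, a moderate weight is bounded above by a weight with logarithmic poles along the boundary of a smooth compactification. So a moderate semipositive metric extends as a singular semipositive metric on some extension of the line bundle.

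\begin{lemma}\label{l_metrics}
The metrics on $\theta_i$ and $e_\beta$ are semipositive and moderate.
\end{lemma}
\begin{proof}
The bundles $E_k$ are semipositive by \cite{Berndtsson}, and so $\theta_i$ is semipositive. As $dd^c\phi\geq0$, P\u aun's theorem \cite{Paun} says that $dd^c\psi_\beta\geq0$ on the total space. The curvature of $e_\beta$ is a positive multiple of the fibre integral of $(dd^c\psi_\beta)^{n+1}$, and so it is semipositive.

Near each of its points, a fibre is a graph of slope at most one over a ball in its tangent space. The largest radius, at most one, which works for the whole fibre is a semi-algebraic function on $S$ which is locally bounded away from zero. Apply the mean value inequality on these balls. For each $k$ we get a continuous semi-algebraic function $R$ on $S$ such that
\[
e^{\psi-k\phi}\leq R\cdot\Bigl(\int e^{\psi-k\phi}\Bigr)\cdot(dd^c\phi)^n,
\]
for every singular semipositive metric $\psi$ on $K+kL$ over a fibre.

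Taking $\psi=\log|\sigma|^2$, we see that the squared $L^2$ norm is at least $R^{-1}$ times the squared sup norm. The latter is continuous and semi-algebraic, and so $\theta_i$ is moderate.

Now embed the family in a product $\PP^{N'}\times S$ by a multiple of $K+\beta L$, twisted from the base. This gives a semi-algebraic metric $\psi'$ on $K+\beta L$ which is Fubini--Study on the fibres. Taking $\psi=\psi_\beta$ above, we get $\psi_\beta\leq\psi'+\log R'$, for a continuous semi-algebraic function $R'>0$ on $S$. The Deligne metric is monotone on fibrewise positive metrics. The Deligne metric of a Fubini--Study metric is a norm of the Chow form, up to a bounded factor \cite{Zhang}. Thus $e_\beta$ is moderate.
\end{proof}

On a fibre $X$ with $\phi=\phi_0+u$, the weight of $e_\beta$ is $\EE_\beta(\psi_\beta)$ up to a constant. Here $\EE_\beta$ is the functional $\EE$ for the polarisation $K_X+\beta L$. We denote this weight by $P_\beta(u)$. The comparison with the K-energy in the next lemma adapts an idea of Darvas and Zhang \cite{DZ}.

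\begin{lemma}\label{l_coercive}
There is a constant $\alpha>0$ such that if $\beta$ is sufficiently large and $J(u)\leq J_A(u)+1$ then
\[
P_\beta(u)\geq\beta\EE(u)+\alpha J(u)-C_\beta.
\]
\end{lemma}
\begin{proof}
Let $\psi_0$ be the metric on $K_X$ given by $e^{\psi_0}=\MA(0)$. We use $\psi_0+\beta\phi_0$ as the reference metric for $\EE_\beta$. Fix $b$ such that $\chi=-\Ric\omega+b\omega$ is K\"ahler and let $\gamma=\beta-b$. Let $w$ be the solution of
\[
\MA(w)=e^{\gamma w-\beta u}\MA(0),
\]
and put $\psi=\psi_0+\beta\phi_0+\gamma w$. Then $dd^c\psi=\chi+\gamma\omega_w>0$ and $\int e^{\psi-\beta\phi}=1$. Concavity of the energy and Jensen's inequality give
\[
\EE_\beta(\psi)-\EE_\beta(\psi_\beta)\leq\int(\psi-\psi_\beta)\,e^{\psi_\beta-\beta\phi}\leq0.
\]
On the other hand,
\begin{align*}
\EE_\beta(\psi)&=\frac{\int_0^1\int\gamma w\,(\chi+\gamma\omega_{tw})^n\,dt}{\int(\chi+\gamma\omega)^n}\\
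&=\gamma\EE(w)+\mathcal J_\chi(w)+O\Bigl(\frac{1+J(w)}\gamma\Bigr).
\end{align*}
To check the error term we may add a constant to $w$, so that $\sup w=0$. Since $\chi\leq C\omega$, every integral $\int(-w)\,\chi^j\wedge\omega_{tw}^{n-j}$ is then bounded by a constant times $-\EE(w)$.

The equation for $w$ gives
\[
\mathcal J_\chi(w)=\mathcal M(w)-\int(\gamma w-\beta u)\MA(w)+b\EE(w)-b\int w\MA(w).
\]
Putting these together, we get
\[
P_\beta(u)-\beta\EE(u)\geq\mathcal M(w)+\beta J(u,w)-\frac C\beta\,(1+J(w)).
\]
As $J(u,w)$ is invariant under $A$, the quasi-triangle inequality implies that
\[
J(u)-1\leq J_A(u)\leq C\bigl(J_A(w)+J(u,w)\bigr)\quad\text{and}\quad J(w)\leq C\bigl(J(u)+J(u,w)\bigr).
\]
The first of these and (2) of \eqref{t_analytic} give $\mathcal M(w)+J(u,w)\geq2\alpha J(u)-C$, for some $\alpha>0$ independent of $\beta$. The second absorbs the error term when $\beta$ is large.
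\end{proof}

Let $x\in H_m$ be the point given by a basis of $H^0(X,L^m)$ which is orthonormal for $e^{-m\phi_0}\MA(0)$. If $g\in G=\SL_{N+1}$ then the fibre over $g\cdot x$ is $X$, with a Fubini--Study metric $\phi_0+u_g$. In a suitable orthonormal basis $s_0,\dots,s_N$,
\[
u_g=\frac1m\log\sum e^{m\tau_i}|s_i|^2e^{-m\phi_0},\qquad\text{where}\qquad\sum\tau_i=0.
\]
Let $\tau=\tau(g)=\max\tau_i$. This is a positive multiple of the logarithm of the operator norm of $g$, so it is a proper function on $G$. The next estimate is a form of \cite[7.7]{BBGZ}.

\begin{lemma}\label{l_bergman}
Fix $0<\eta\leq1$. If $m$ is sufficiently large then there is a constant $C$ such that, for all $g\in G$,
\[
|\sup u_g-\tau|\leq C,\qquad\EE(u_g)\geq-\eta\tau-C\qquad\text{and}\qquad J(u_g)\leq2\tau+C.
\]
\end{lemma}
\begin{proof}
We have $u_g\leq u_1+\tau$. As every $s_i$ has sup norm at least one, $\sup u_g\geq\tau$. This is the first inequality. Let
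\[
c_i=\int_X\frac{|s_i|^2}{\sum|s_j|^2}\,\MA(u_1).
\]
Then $\sum c_i=1$. If $m$ is large then $c_i\leq(1+\eta)/(N+1)$ for every orthonormal basis, by Tian's theorem on Bergman metrics \cite{Tian90}. The energy is convex along the path with exponents $t\tau_i$, and its derivative at $t=0$ is $\sum c_i\tau_i$. Hence
\[
\EE(u_g)-\EE(u_1)\geq\tau-\sum c_i(\tau-\tau_i)\geq-\eta\tau.
\]
The last inequality follows from the first two.
\end{proof}

\begin{proof}[Proof of \eqref{t_csck}]
The reduction of $H_m$ is smooth at $x$. Let $Y$ be the normalisation of the component which contains $x$. Let $S\to Y$ be a projective resolution which is an isomorphism over the smooth locus, so that the orbit map of $x$ lifts to $S$.

Over $G$ the family is $X\times G$. This trivialises all of our line bundles, so that their weights become functions on $G$. Every unit on $G$ is constant. Therefore a relation in $\Pic(S)_\Q$ gives the same relation between these functions, up to a constant.

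Let $F_i(g)$ be the weight of $\theta_i$. The quotient map in \eqref{l_cone} is constant over $G$. The squared norm of a fixed vector of $E_k$ is at most a constant times $\int e^{-ku_g}\omega^n$. So (1) of \eqref{t_analytic} and \eqref{l_bergman} imply that
\[
F_i(g)\geq-C_1\tau-C,
\]
where $C_1$ does not depend on $m$. From now on $C$ denotes a constant which does not depend on $g$.

Pick a neighbourhood $\Omega$ of $\lambda+ce$ in $\Lambda$ and a constant $C_0$, such that every point of $\Omega$ is a non-negative combination of the $\theta_i$, with coefficients whose sum is at most $C_0$. Pick a rational number $t>0$ such that $tC_0C_1<\alpha/3$. Let
\[
\theta=\lambda+cz_m+\frac1t\,(\lambda+\beta z_m-e_\beta).
\]
First take $\beta$ large and then take $m$ large. We may assume that $\theta\in\Omega$, that \eqref{l_coercive} applies, and that \eqref{l_bergman} holds with $\beta\eta<\alpha/3$. As $z_m$ is trivial on $S$, we have
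\[
(1+t)\lambda=e_\beta+t\theta\qquad\text{in}\qquad\Pic(S)_\Q.
\]
By \eqref{l_metrics} this gives $\lambda$ a moderate semipositive metric $\Psi$. If $J(u_g)\leq J_A(u_g)+1$ then
\begin{align*}
(1+t)\Psi(g)&\geq\beta\EE(u_g)+\alpha\bigl(\tau-\EE(u_g)\bigr)-tC_0C_1\tau-C\\
&\geq(\alpha-\beta\eta-tC_0C_1)\,\tau-C\\
&\geq\frac\alpha3\,\tau-C.
\end{align*}
Let $\tilde A\subset G$ be the identity component of the stabiliser of $x$. It maps onto $A$, and so every coset of $\tilde A$ contains an element $g$ for which this estimate holds. The Futaki invariant vanishes, and so $\tilde A$ acts trivially on the fibre of $\lambda$ at $x$ \cite{Donaldson02}.

Extend $\Psi$ to a singular semipositive metric on an extension $\bar\lambda$ of $\lambda$ to a smooth compactification $\bar S$. By the Ohsawa--Takegoshi theorem \cite{Demailly} there is an ample line bundle $B$ on $\bar S$, with a Fubini--Study metric $\phi_B$, with the following property. For every sufficiently divisible $k$, a suitable basis $(\sigma_i)$ of $H^0(\bar S,k\bar\lambda+B)$ satisfies
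\[
\log\sum|\sigma_i|^2\geq k\Psi+\phi_B.
\]
By \eqref{t_ample}, $\lambda$ is ample on $Y$. So for some $k_0$ there are finitely many sections $\sigma'_j$ of $k_0\lambda-B$ on $S$ with no common zero over the smooth locus of $Y$. The function $e^{\phi_B}\sum|\sigma'_j|^2$ on $G$ is positive, continuous and semi-algebraic. Its logarithm is therefore at least $-C_2(1+\tau)$, where $C_2$ does not depend on $k$.

The products $\sigma_i\sigma'_j$ descend to sections of $(k+k_0)\lambda$ on $Y$. Take $k$ large, and let $W$ be a finite dimensional $G$-module of sections which contains these products and which embeds $Y$. Let $\hat x\in W^\vee$ be a non-zero vector over $x$. It is fixed by $\tilde A$, and every coset of $\tilde A$ contains an element $g$ such that
\[
\log\|g\cdot\hat x\|^2\geq k\Psi(g)-C_2\tau-C\geq\tau-C.
\]
Hence $G/\tilde A\to W^\vee$ is proper, and the orbit of $\hat x$ is closed.

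Let $\bar Y$ be the closure of $Y$ in $\PP(W)$, and let $Y_0\subset Y$ be the open subset over which the reduction of $H_m$ is smooth. The cone over $\bar Y\setminus Y_0$, including the origin, is closed, invariant and disjoint from the orbit of $\hat x$. So there is an invariant homogeneous polynomial $s$ which vanishes on this cone but not at $\hat x$. Then $Y_s\subset Y_0$ is affine and the orbit of $x$ is closed in it.

The corresponding open subscheme $U$ of $H_m$ is affine. As $G$ is reductive, $s$ lifts to an invariant section over $U$. By \eqref{l_zero} a power of this section extends by zero to $H_m$. Thus $x$ is polystable.
\end{proof}

\section{Moduli of Fano varieties}

The next lemma is the minimisation of the CM degree, which is known. The argument is that of Blum and Xu \cite{BX}, and we include it to fix the signs.

\begin{lemma}\label{l_minimise}
Let $X$ and $X'$ be families of $\Q$-Fano varieties over the germ $0\in T$ of a smooth curve, which are identified away from $0$. Let $e$ and $e'$ be the classes formed from the same multiple of the relative anticanonical divisors.

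If $X'_0$ is K-semistable then a regular section of a positive multiple of $-e'$ is a regular section of the same multiple of $-e$.
\end{lemma}
\begin{proof}
Let $t$ be a local parameter and let $k$ be sufficiently divisible. Pick a basis $s_1,\dots,s_l$ of $H^0(X',-kK_{X'/T})$ such that the sections $t^{-c_i}s_i$ form a basis of $H^0(X,-kK_{X/T})$. By the definition of $e$, we have to show that the limit of $\sum c_i/kl$ is not positive.

Let $\operatorname{ord}$ be the order of vanishing along $X_0$, and let $a\geq0$ be its log discrepancy with respect to $(X',X'_0)$. As $\operatorname{ord}t=1$, this is also its discrepancy with respect to $X'$. Hence
\[
c_i=\operatorname{ord}(\operatorname{div}_{X'}s_i)-ka.
\]
The divisor $D=\frac1{kl}\sum\operatorname{div}_{X'}s_i$ restricts to a basis type divisor on $X'_0$. By inversion of adjunction $(X',X'_0+\delta_kD)$ is log canonical, where $\delta_k=\delta_k(X'_0)$. Thus
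\[
\frac1{kl}\sum c_i=\operatorname{ord}D-a\leq a\Bigl(\frac1{\delta_k}-1\Bigr),
\]
and $\delta_k$ converges to $\delta(X'_0)\geq1$.
\end{proof}

\begin{proof}[Proof of \eqref{t_fano}]
Write $H=H_m$. As klt singularities are rational, (1) follows from \eqref{t_ample}.

Let $U\to M$ be as in \eqref{t_kmoduli}. On the normalisation $H^\nu$ we have $\lambda=-e/I$. The two linearisations agree, since $G$ has no characters \cite[1.4]{GIT}. It follows that the stabilisers of points of $U$ act trivially on a multiple of $\lambda$, so that $\lambda$ descends to $M$ \cite[10.3]{Alper}. The descended class is ample on the normalisation of the projective scheme $M$, and so it is ample.

We check that an invariant section of a positive multiple of $\lambda$ on $H^\nu$ vanishes at every point $x$ over $H\setminus U$. The central fibre of the test configuration in (4) of \eqref{t_kmoduli} belongs to $\mathfrak F$. So, after a base change, this test configuration is induced by a one parameter subgroup of $G$ under which $x$ has a limit in $H^\nu$. Our section defines a section of a multiple of $\lambda$ on the base $\PP^1$ of the compactified test configuration. The degree of $\lambda$ on this curve is a positive multiple of the Futaki invariant, which is negative. Thus the section vanishes at $x$. In particular, every semistable point of $H$ belongs to $U$.

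Conversely, let $s$ be a section of a positive multiple of $\lambda$ on $M$, regarded as an invariant section on $U$. We claim that $s$ extends to $H^\nu$. On a component which misses $U$ we extend by zero. On the other components it suffices to show that $s$ has no pole along a germ $T\to H^\nu$ whose general point lies over $U$. Let $X$ be the corresponding family. After a base change, (3) of \eqref{t_kmoduli} gives a K-semistable family $X'$ which agrees with $X$ away from $0$. The section $s$ is regular for $X'$, and so it is regular for $X$ by \eqref{l_minimise}. This proves the claim.

The extension is invariant, so it vanishes over $H\setminus U$. By \eqref{l_zero} we may replace $s$ by a power which extends by zero to $H$. Then $H_s$ is the inverse image of the affine scheme $M_s$, and so it is affine. Thus the semistable locus is $U$ and its quotient is $M$. The statements about polystable and stable points now follow from (1) of \eqref{t_kmoduli}. This is (2).

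Pick invariant sections $s_1,\dots,s_a$ of $k\lambda$ such that the affine schemes $H_{s_i}$ cover $U$. Passing to powers, we may assume that $k\lambda$ is very ample on $H$, by (1), and that the coordinate ring of each $H_{s_i}$ is generated by finitely many fractions $\sigma/s_i$, where $\sigma\in H^0(H,k\lambda)$. Let $W$ be a finite dimensional $G$-module of sections which contains all of these and which embeds $H$. Let $\bar H$ be the scheme theoretic closure of $H$ in $\PP(W)$.

Each $H_{s_i}$ is closed in $\PP(W)_{s_i}$, and so $H_{s_i}=\bar H_{s_i}$. Hence $M$ is an open subscheme of $\bar H\git G$ whose inverse image is $U$. As $M$ is projective, $U$ is both open and closed in the semistable locus of $\bar H$. If its complement in this locus were non-empty then it would meet the dense open subset $H$. This is impossible, since invariant sections vanish on $H\setminus U$. This is (3).
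\end{proof}

\end{document}
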